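\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Defn}[Theorem]{Definition}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tilt}{Tilt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathbb O}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cC}{\mathcal C}
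\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sF}{\mathsf F}
\newcommand{\sV}{\mathsf V}
\newcommand{\sM}{\mathsf M}
\newcommand{\St}{\mathrm{St}}
\newcommand{\osc}{\mathrm{sc}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}

\title[Lusztig's formula for orthosymplectic supergroups]{A Lusztig character formula for orthosymplectic supergroups via contravariant forms and the Brauer category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible characters of the supergroup $OSp(m|2n)$ in large characteristic $p$ in terms of ordinary affine Kazhdan--Lusztig polynomials. First we prove that, for fixed $m,n$ and $p\gg0$, the simple modules of the restricted enveloping algebra have the same characters as those of the small quantum supergroup at a $p$-th root of unity. This extends the comparison theorem of Andersen--Jantzen--Soergel to blocks of every degree of atypicality. We then realize the indecomposable projective modules as images of explicit objects of the Brauer category. Their characters are sums of orthosymplectic Schur functions whose coefficients are values of antispherical Kazhdan--Lusztig polynomials of affine type $D$.
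\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Lusztig's conjecture expresses the irreducible characters of a reductive group in characteristic $p$ through affine Kazhdan--Lusztig polynomials. For a fixed root system and large $p$ it was proved in two steps. Andersen--Jantzen--Soergel \cite{AJS} compared the group with the quantum group at a $p$-th root of unity, and the quantum characters were computed by Kazhdan--Lusztig and Kashiwara--Tanisaki \cite{KL,KT}.

For orthosymplectic Lie superalgebras in characteristic zero, the Kazhdan--Lusztig theory is due to Bao--Wang \cite{BW}. It is governed by tensoring with the natural module, which is an action of the affine Brauer category. Gao--Rui--Song--Wu \cite{GRSW} and Brundan--Savage--Webster \cite{BSW} showed that, in odd characteristic $p$, such actions yield $2$-representations of an $\imath$-Kac--Moody $2$-category of affine type. An interpretation of decomposition numbers in the manner of Ariki's theorem is named as a goal in \cite{GRSW}. This picture suggests that affine Kazhdan--Lusztig polynomials should control the modular representations of $OSp(m|2n)$ when $p$ is large. We prove that they do.

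Fix $m,n\ge1$ and put $l=\lfloor m/2\rfloor$. Let $G=OSp(m|2n)$ over an algebraically closed field $\kk$ of characteristic $p$, with Lie superalgebra $\g$ and weight lattice $X=\Z^n\oplus\Z^l$. For $f\in X$, let $Z(f)$, $L(f)$ and $Q(f)$ be the baby Verma module, its simple quotient, and their projective cover, in the category of $X$-graded modules over the restricted enveloping algebra $u(\g)$. Let $Z_\zeta(f)$ and $L_\zeta(f)$ be the corresponding modules over the small quantum supergroup at a primitive $p$-th root of unity $\zeta$ in characteristic zero.

\begin{THEOREM}\label{thm:A}
There is a constant $p_0=p_0(m,n)$ such that, for $p>p_0$ and all $f,g\in X$,
\[
[Z(g):L(f)]=[Z_\zeta(g):L_\zeta(f)],\qquad \ch L(f)=\ch L_\zeta(f).
\]
\end{THEOREM}

To state the character formula, let $x_1,\dots,x_n,y_1,\dots,y_l$ be the exponentials of the basis of $X$. The orthosymplectic Schur function of a partition $\nu$ is
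\[
\osc_\nu=\det(h_{\nu_i-i+j}-h_{\nu_i-i-j})_{i,j},\qquad
\sum_{k}h_kt^k=\frac{\prod_j(1+x_jt)(1+x_j^{-1}t)}{(1-t)^{m-2l}\prod_i(1-y_it)(1-y_i^{-1}t)}.
\]
Given a $p$-regular partition $\lambda$, choose an even integer $N>|\lambda|$ with $2N\equiv m-2n\pmod p$, and regard partitions as weights of $\mathfrak{so}_{2N}$. Put $n_{\nu,\lambda}=0$ unless $\nu$ and $\lambda$ are conjugate under the $p$-dilated dot action of the affine Weyl group of type $D_N$. If they are conjugate, write $\nu=y\cdot\lambda_0$ and $\lambda=w\cdot\lambda_0$, where $\lambda_0$ lies in the closed fundamental alcove and $y,w$ are maximal in their cosets modulo the stabilizer of $\lambda_0$. Then let
\[
n_{\nu,\lambda}=n_{y,w}(1),
\]
where $n_{y,w}$ is the antispherical Kazhdan--Lusztig polynomial of \cite{Soe97}. Write $\sM$ for the Mullineux involution on $p$-regular partitions. Let $\sigma$ change the sign of the last coordinate of a weight if $m$ is even, and let $\sigma=1$ if $m$ is odd. Finally, put $\theta=(p-1)\rho_0+\rho_1$, where $\rho_0$ and $\rho_1$ are the half-sums of the even and odd positive roots fixed in Subsection~\ref{ss:roots}.

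\begin{THEOREM}\label{thm:B}
Let $p$ be sufficiently large. Suppose that $L(\mu)$ extends to the identity component of $G$; if $m=2$, suppose also that the last coordinate of $\mu$ has absolute value less than $p$. Replacing $\mu$ by $\sigma\mu$ if necessary, we have $2\theta-\mu=(\xi\,|\,\eta)$ for $p$-regular partitions $\xi$ and $\eta$, and the concatenation $(\xi,\sM\eta)$ is a $p$-regular partition. With $\lambda=\sM(\xi,\sM\eta)$,
\[
\sum_{\mu'\in\{\mu,\sigma\mu\}}\ch Q(\mu')=\sum_\nu n_{\nu,\lambda}\,\osc_\nu .
\]
\end{THEOREM}

Theorem~\ref{thm:A} is proved in Subsection~\ref{ss:proofA}. Theorem~\ref{thm:B} is a special case of Theorem~\ref{thm:formula}, which also covers spin weights and allows one to separate $\mu$ from $\sigma\mu$. By reciprocity, these formulas give all the multiplicities $[Z(g):L(f)]$, and hence all irreducible characters of $G$; see Corollary~\ref{cor:all}. Neither theorem assumes that the weights are regular or typical.

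We do not obtain an explicit value of $p_0$. Some bound is necessary, since $GL_n$ is a Levi subgroup of $G$ and the counterexamples of \cite{Wil} apply.

\subsection{Comparison with the reductive case}

The outline of the proof of Theorem~\ref{thm:A} is taken from \cite{AJS}. One deforms the highest weights, recovers morphisms of projective modules from their localizations in codimension one, and produces a model over a ring that does not depend on $p$. In \cite{AJS} this requires an explicit determination of the constants that describe translation functors.

We avoid that calculation. We work over a single ring that has both the modular and the quantum category as specializations, and we keep track of contravariant forms. Since the natural module has one-dimensional weight spaces, the forms determine all local constants up to sign (Proposition~\ref{prop:rigid}). The signs need not be computed: they take finitely many values, and they are the same for both specializations. Even and odd roots are treated by the same argument.

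\subsection{The role of the Brauer category}

To compute the quantum characters we pass through the Brauer and Birman--Murakami--Wenzl (BMW) categories. The first fundamental theorem of invariant theory can fail for supergroups in positive characteristic \cite{CEKO}. We show that the Brauer category is nevertheless full on the modules $K\otimes V^{\otimes d}$, for all $d$, where $V$ is the natural module and $K$ is a fixed Kac module for $GL(V)$ (Proposition~\ref{prop:full}). Projective modules therefore come from indecomposable Brauer objects, and we identify these objects. Theorem~\ref{thm:A} then shows that, when such an object is lifted to the BMW category at $\zeta$, exactly one of its summands has a nonzero image.

\subsection{Related work}

Shu--Wang \cite{SW} classified the simple modules of orthosymplectic supergroups in odd characteristic. Simplicity criteria for induced modules were obtained by Zhao \cite{Zhao} and, for supergroups of type I, by Shibata \cite{Shi}. On the quantum side we use the Shapovalov determinant of Heckenberger--Yamane \cite{HY}. Vay \cite{Vay} adapted part of \cite{AJS} to their algebras and proved a linkage principle. For $\mathfrak{gl}(m|n)$, the equality of modular and quantum dimensions for large $p$ was conjectured by C.~Zhang \cite[\S11.5]{Zha}.

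The use of $K\otimes V^{\otimes d}$ goes back to Brundan--Stroppel \cite{BS}. The realization of projective modules of a Frobenius kernel by tilting modules is classical; see \cite{Don93,Jan,Sob}. Rui--Si \cite{RS} derived the decomposition numbers of BMW algebras from Soergel's tilting character formula. The results of \cite{GRSW,BSW} motivated this paper but are not used in the proofs.

\subsection{Organization of the paper}

Section~\ref{sec:setup} introduces the deformed category. Section~\ref{sec:local} describes its localizations in codimension one, and Section~\ref{sec:comparison} proves Theorem~\ref{thm:A}. Section~\ref{sec:brauer} identifies projective modules with Brauer objects. Section~\ref{sec:formula} proves the character formula.

\section{The orthosymplectic supergroup and its quantum deformation}\label{sec:setup}

A \emph{constant} is a number depending only on $m$ and $n$. We assume throughout that $p$ is larger than a suitable constant, which is increased finitely many times.

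\subsection{Root data}\label{ss:roots}

Let $V=V_{\bar0}\oplus V_{\bar1}$ have dimension $(m|2n)$ and carry a nondegenerate even supersymmetric form. Then $G=OSp(V)$ has even part $G_0=O(V_{\bar0})\times Sp(V_{\bar1})$. The character group $X$ of a maximal torus $T$ has the ordered basis $\delta_1,\dots,\delta_n,\varepsilon_1,\dots,\varepsilon_l$. It is orthogonal, with $(\varepsilon_i,\varepsilon_i)=1=-(\delta_j,\delta_j)$. The first $n$ coordinates of $f\in X$ form its \emph{$\delta$-part}, and their sum modulo $2$ is its parity $\bar f$. The weights of $V$ are $\pm\delta_j$, $\pm\varepsilon_i$, and also $0$ if $m$ is odd. Each has multiplicity one.

A root is positive if its first nonzero coordinate is positive. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, where $r=n+l$, and let $\rho=\rho_0-\rho_1$. Let $\Phi$ be the set of positive roots that are not twice a root. For $\beta\in\Phi$ put
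\[
b_\beta=\begin{cases}p,&\beta\text{ even},\\ 2,&\beta\text{ odd and isotropic},\\ 2p,&\beta\text{ odd and not isotropic}.\end{cases}
\]

A $G_1T$-module is a finite-dimensional $X$-graded $u(\g)$-module on which $\operatorname{Lie}T$ acts according to the grading. Let $\St$ be the Steinberg module of the identity component $G_0^\circ$. The PBW theorem gives
\begin{equation}\label{eq:chZ}
\ch Z(f)=e^{f-\theta}\,\Pi\,\ch\St,\qquad \Pi=\prod_{\alpha>0\text{ odd}}(e^{\alpha/2}+e^{-\alpha/2}).
\end{equation}
For a module $M$ over $G_0$ or $G_0^\circ$, write $\Ind M=U(\g)\otimes_{U(\g_{\bar0})}M$. Its character is $\Pi^2\ch M$. It is projective over $u(\g)$ if $M$ is projective over $u(\g_{\bar0})$.

\subsection{The deformed category}

Let $\OO=W(\kk)[\zeta]$, where $W(\kk)$ is the ring of Witt vectors. It is a complete discrete valuation ring with uniformizer $\pi=\zeta-1$. Put $\KK=\Frac\OO$.

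Let $\fu^+$ be the Nichols algebra over $\KK$ with generators $E_1,\dots,E_r$ and braiding given by the bicharacter
\[
\chi(\alpha,\beta)=(-1)^{\bar\alpha\bar\beta}\zeta^{(\alpha,\beta)}.
\]
It has a PBW basis with one generator for each $\beta\in\Phi$, of height $b_\beta$ \cite{Hec,AAY}. Let $\fu^-$ be the opposite algebra, with generators $F_i$. Denote by $\fu^\pm_\OO$ the $\OO$-subalgebras generated by the $E_i$ and by the $F_i$.

Let $S$ be the power series ring over $\OO$ on a basis of $X$, and let $u_f\in S$ be the linear form corresponding to $f\in X$. Since $\pi^{k-1}/k!\in\OO$ for $k\ge1$, we have
\[
z_f:=\exp(\pi u_f)\in1+\pi S,
\]
and $(z_f-1)/\pi$ is a unit multiple of $u_f$. We regard $\OO$, $\KK$ and $\kk$ as $S$-algebras by setting all $u_f=0$.

\begin{Defn}
Let $A$ be a commutative Noetherian $S$-algebra. An object of $\cC_A$ is a finitely generated $X$-graded $A$-module $M$ with $A$-linear actions of $\fu^+_\OO$ and $\fu^-_\OO$, such that $E_i$ and $F_i$ have degrees $\alpha_i$ and $-\alpha_i$ and
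\[
E_iF_j-(-1)^{\bar\alpha_i\bar\alpha_j}F_jE_i=\delta_{i,j}\frac{K_i-K_i^{-1}}{\zeta-\zeta^{-1}}.
\]
Here $K_i$ acts on $M_f$ by $\zeta^{(\alpha_i,f)}z_{\alpha_i}$, and the fraction is computed in $S$.
\end{Defn}

Thus $\cC_\KK$ is the category of graded modules over the small quantum supergroup. By the triangular decomposition, the free object on a vector of weight $f$ is $\fu_\OO^-\otimes\fu_\OO^+\otimes A$. Its highest weight quotient is the baby Verma module $Z_A(f)=\fu^-_\OO\otimes A$.

The vector representation of the quantum supergroup \cite{Yam,LZZ} is given by finitely many matrices over $\mathbb Q(q^{1/2})$ that are regular at $q^{1/2}=1$. For large $p$ it therefore specializes to an $\OO$-form $V_\OO$ of $V$. It is simple over $\KK$, because $V$ is simple, and so it is a module over $\fu_\OO^\pm$. For $M\in\cC_A$, the module $V\otimes M:=V_\OO\otimes_\OO M$ belongs to $\cC_A$, with
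\[
E_i\mapsto E_i\otimes1+K_i\varsigma^{\bar\alpha_i}\otimes E_i,\qquad
F_i\mapsto F_i\otimes K_i^{-1}+\varsigma^{\bar\alpha_i}\otimes F_i,
\]
where $\varsigma$ is the parity operator.

\begin{Lemma}
The category $\cC_\kk$ is the category of $G_1T$-modules.
\end{Lemma}

\begin{proof}
Modulo $\pi$, the $E_i$ act on the tensor powers of $V$ as Chevalley generators. The algebra $u(\g)$ acts faithfully on the sum of these powers. Hence there is a surjection $\fu^+_\OO\otimes\kk\to u(\mathfrak n^+)$. Both algebras have dimension $\prod_\beta b_\beta$, so it is an isomorphism. The same holds for $\fu^-_\OO$, and the triangular decompositions give the claim.
\end{proof}

The following facts are proved as in \cite[\S\S2--4]{AJS}, using only the triangular decomposition. Suppose that $A$ is complete local, possibly a field. Then $Z_A(f)$ has an indecomposable projective cover $Q_A(f)$. Projective objects have $Z$-flags, that is, filtrations by baby Verma modules. Their morphism spaces are free and commute with base change. The multiplicity $(Q_A(f):Z_A(g))$ equals the composition multiplicity $[Z(g):L(f)]$ over the residue field. The exact functor $V\otimes-$ preserves projectives, and $V\otimes Z_A(f)$ has a $Z$-flag with one factor $Z_A(f+\gamma)$ for each weight $\gamma$ of $V$.

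\subsection{Contravariant forms}

A bilinear form on $M\in\cC_A$ is \emph{contravariant} if distinct weight spaces are orthogonal and $E_i$ and $K_iF_i$ are adjoint to each other on both sides. There is a corresponding duality on $A$-free objects. Let $Z'_A(f)$ be the dual of $Z_A(f)$. As usual,
\begin{equation}\label{eq:ext}
\Hom(Z_A(f),Z'_A(g))=A^{\delta_{f,g}},\qquad \Ext^1(Z_A(f),Z'_A(g))=0.
\end{equation}
A \emph{polarization} is a symmetric contravariant form that induces an isomorphism with the dual. The module $V_\OO$ has one. The formulas for the tensor product show that the product of polarizations on $V_\OO$ and $M$ is a polarization on $V\otimes M$.

Every $Q_S(f)$ is isomorphic to its dual. Indeed, $u(\g)$ is a Frobenius algebra, so the dual of $Q(f)$ is projective, and projective $G_1T$-modules are determined by their characters. The resulting isomorphism lifts to $S$ by Nakayama's lemma.

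We equip $Z_S(f)$ with the symmetric contravariant form in which the generator has norm $1$. Fix $\beta\in\Phi$. There is at most one integer $t$ such that
\begin{equation}\label{eq:t}
0<t<b_\beta,\qquad 2(f+\rho,\beta)\equiv t(\beta,\beta)\pmod p,\qquad t\text{ is odd if }\beta\text{ is odd}.
\end{equation}
If it exists, put $f\dn=f-t\beta$. Then \eqref{eq:t} holds for $f\dn$ with $t$ replaced by $b_\beta-t$. Thus $\dn$ is a permutation of the set on which it is defined. Its inverse is denoted by $\up$. Both depend on $\beta$.

Put $S^\emptyset=S[u_\beta^{-1}\mid\beta\in\Phi]$. By a \emph{local ring at $\beta$} we mean a complete discrete valuation ring $D$ that dominates $S_{(u_\beta)}$, has uniformizer $u=u_\beta$, and has an algebraically closed residue field.

\begin{Lemma}\label{lem:det}
\begin{itemize}
\item[(1)] The map $Z(f)\to Z'(f)$ given by the form is an isomorphism over $S^\emptyset$.
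\item[(2)] Over a local ring $D$ at $\beta$, this map is an isomorphism if $f\dn$ is undefined. Otherwise its cokernel is the simple object of highest weight $f\dn$, and $Z_D(f)/u$ has exactly two composition factors, of highest weights $f$ and $f\dn$.
\end{itemize}
\end{Lemma}

\begin{proof}
We use the Shapovalov determinant formula of \cite{HY}. It says that, up to a unit of $S[\pi^{-1}]$, the determinant of the form on the weight space $f-\gamma$ is
\[
\prod_{\beta\in\Phi}\ \prod_{0<t<b_\beta}\Bigl((-1)^{\bar\beta}\zeta^{2(f+\rho,\beta)}z_\beta^2-\chi(\beta,\beta)^t\Bigr)^{P(\gamma,\beta,t)}.
\]
Here $P(\gamma,\beta,t)$ counts the PBW monomials of weight $\gamma$ in which the generator for $\beta$ has exponent at least $t$. Each factor is a power of $\pi$ times a unit of $S$, multiplied by $u_\beta$ exactly when \eqref{eq:t} holds.

Over $\Frac(S/\pi)$, the module $Z(f)$ is a baby Verma module for $\g$ with regular semisimple $p$-character, so it is simple \cite{Zhao}. Hence the determinant is not divisible by $\pi$. This proves (1) and the first assertion of (2).

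Suppose that \eqref{eq:t} holds, and work over $D/u$. The Jantzen filtration $Z^1\supseteq Z^2\supseteq\cdots$ of $Z(f)$ satisfies
\[
\sum_{i>0}\ch Z^i=c(f):=\frac{e^{-t\beta}-e^{-b_\beta\beta}}{1-e^{-b_\beta\beta}}\ch Z(f),
\]
and $\ch Z(f\dn)=c(f)+c(f\dn)$. The radical of $Z(f\dn)$ has character at most $c(f\dn)$, so $\ch L(f\dn)\ge c(f)$. On the other hand, $Z^1$ has highest weight $f\dn$, so $\ch Z^1\ge\ch L(f\dn)$. Therefore $Z^1=L(f\dn)$ and $Z^2=0$, which proves (2).
\end{proof}

\section{Localization in codimension one}\label{sec:local}

By Lemma~\ref{lem:det}(1) and \eqref{eq:ext}, an object $M$ of $\cC_S$ with a $Z$-flag decomposes over $S^\emptyset$ as
\[
M\otimes S^\emptyset=\bigoplus_{h\in X}Z(h)\otimes M[h].
\]
We call $M[h]$ the \emph{stalk} at $h$. Over a local ring $D$ at $\beta$, stalks are vector spaces over $\Frac D$. Morphisms are determined by their effect on stalks, and a polarization of $M$ induces a nondegenerate symmetric form on each stalk. We say that $M$ is \emph{multiplicity-free} if its stalks have rank at most one. All contravariant forms on such an object are symmetric. Hence multiplicity-free projectives over $S$ admit polarizations.

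\subsection{Lattices and edge maps}

Fix $\beta$ and a local ring $D$ at $\beta$, and omit the subscript $D$ in this subsection. By Lemma~\ref{lem:det}(2) and reciprocity, $Q(h)=Z(h)$ if $h\up$ is undefined. Otherwise there is an exact sequence
\begin{equation}\label{eq:Q}
0\to Z(h\up)\to Q(h)\to Z(h)\to0.
\end{equation}
The object $Q(h)$ is a summand of the self-dual object $Q_S(h)\otimes D$. Its dual is therefore projective with the same character. So $Q(h)$ admits a polarization, and we fix one.

Let $M$ have a $Z$-flag. Let $C_h(M)\subseteq M[h]$ be the lattice dual to $\Hom(M,Z'(h))\subseteq M[h]^*$. By \eqref{eq:ext}, $C_h$ is exact on objects with $Z$-flags. If $h\up$ is defined, choose a nonzero map $Z'(h\up)/u\to Z'(h)/u$. It factors through $L(h)$ and induces a natural \emph{edge map}
\[
\varphi_h:C_h(M)/u\longrightarrow C_{h\up}(M)/u.
\]
This map is bijective for $M=Q(h)$. We put $\varphi_h=0$ if $h\up$ is undefined.

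\begin{Lemma}\label{lem:local}
\begin{itemize}
\item[(1)] The morphisms between two projective objects are exactly the families of maps on stalks that preserve the lattices $C_h$ and commute with the edge maps.
\item[(2)] Let $M$ be a polarized projective object. The dual lattice $C_h^\vee$ is the inverse image of $\ker\varphi_h$ in $C_h$. In particular $uC_h\subseteq C_h^\vee\subseteq C_h$.
\item[(3)] The edge maps can be rescaled, independently of $M$, so that for every polarized projective $M$ they induce isometries
\[
C_h/C_h^\vee\xrightarrow{\ \sim\ }C_{h\up}^\vee/uC_{h\up}.
\]
Here the source carries the reduction of $u(\ ,\ )$ and the target the reduction of $(\ ,\ )$.
\end{itemize}
\end{Lemma}

\begin{proof}
Everything is clear at weights where $\up$ is undefined, so suppose that $h\up$ is defined. Choose generators of $C_h(Q(h))$ and $C_{h\up}(Q(h))$ that correspond under $\varphi_h$. Evaluation on them gives a map
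\begin{equation}\label{eq:homQ}
\Hom(Q(h),M)\longrightarrow\{(a,b)\in C_h(M)\oplus C_{h\up}(M)\mid\varphi_h(a)=b\bmod u\}.
\end{equation}
Both sides are exact on objects with $Z$-flags, and they vanish on $Z(g)$ for $g\ne h,h\up$. For $M=Z(h)$ the map is clearly bijective. For $M=Z(h\up)$ it is bijective because $\Hom(Q(h),Z(h\up))=u\Hom(Q(h),Z'(h\up))$ by Lemma~\ref{lem:det}(2). Thus \eqref{eq:homQ} is always bijective, and (1) follows.

The polarization identifies $C_h^\vee$ with $\Hom(Z(h),M)\subseteq M[h]$. By \eqref{eq:Q}, this consists of the pairs $(a,0)$ in \eqref{eq:homQ}. This proves (2).

By (2) and a check on indecomposable summands, $\varphi_h$ induces a bijection between the two spaces in (3). Take pairs $(a,b)$ and $(a',b')$ as in \eqref{eq:homQ}, and pull back the form on $M$ along the corresponding two maps. The resulting contravariant form on $Q(h)$ is the fixed polarization composed with an endomorphism. By \eqref{eq:homQ}, this endomorphism acts on the two stalks by scalars congruent modulo $u$. Hence $(b,b')\equiv c_h\,u(a,a')\pmod u$ for a unit $c_h$ that depends only on $Q(h)$. Divide $\varphi_h$ by a square root of $c_h$.
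\end{proof}

We rescale the edge maps in this way. After adjoining $\sqrt u$, the stalks of $Q(h)$ have unit vectors $e_h,e_{h\up}$ such that
\begin{equation}\label{eq:standard}
C_h=Du^{-1/2}e_h,\qquad C_{h\up}=De_{h\up},\qquad \varphi_h(u^{-1/2}e_h)=e_{h\up}.
\end{equation}
If $h\up$ is undefined, there is a unit vector $e_h$ with $C_h=De_h$. We call these vectors the \emph{standard frame} of $Q(h)$.

\subsection{Translation functors}

A \emph{class} is an equivalence class in $X$ for the relation generated by $h\sim h\up$, for all $\beta\in\Phi$. For a class $\Omega$, let $\pr_\Omega$ be the projection onto the stalks at the weights in $\Omega$. Over a local ring at $\beta$ it is the projection onto a sum of blocks. It is therefore defined on projective objects of $\cC_S$, since their endomorphism algebras are free over $S$.

A \emph{step} is a functor $\pr_{\Omega'}(V\otimes\pr_\Omega(-))$. Let $\Theta$ be a composite of steps. It is exact and preserves projectives, $Z$-flags and polarizations. With $\Theta[f,h]=(\Theta Z(f))[h]$, there is an orthogonal decomposition
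\begin{equation}\label{eq:stalks}
(\Theta M)[h]=\bigoplus_fM[f]\otimes\Theta[f,h],
\end{equation}
natural in $M$.

\begin{Defn}
The functor $\Theta$ is \emph{admissible} if each $\Theta[f,h]$ has rank at most one and, for each $f$, at most $\dim V$ of them are nonzero. It is \emph{thin} if $\bigoplus_h\Theta[f,h]$ has rank at most one for every $f$.
\end{Defn}

Steps are admissible, thin functors are admissible, and a composite of thin functors is thin.

\subsection{Rigidity}

\begin{Prop}\label{prop:rigid}
Let $D$ be a local ring at $\beta$. Let $M$ be one of the following polarized projective objects, with orthonormal bases of its stalks over $\Frac D(\sqrt u)$.
\begin{itemize}
\item[(a)] A multiplicity-free object, with any choice of unit vectors.
\item[(b)] The object $\Theta Q_D(f)$, with $\Theta$ admissible. The bases are obtained by \eqref{eq:stalks} from the standard frame and any unit vectors of the spaces $\Theta[f',h]$.
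\end{itemize}
Then there is an isomorphism from a direct sum of objects $Q_D(h)$ to $M$ whose matrices on stalks, with respect to the standard frames and the given bases, have all nonzero entries in
\[
\{\pm1,\pm\sqrt{-1}\}\cdot\{u^{-1/2},1,u^{1/2}\}.
\]
\end{Prop}

\begin{proof}
We find a basis of each $C_h=C_h(M)$ such that the edge maps send basis vectors to basis vectors, up to sign, or to zero. Every unit of $D$ is a square.

If $M[h]$ is spanned by one unit vector $e$, then Lemma~\ref{lem:local}(2) shows that $C_h$ is generated by $e$ or by $u^{-1/2}e$.

Otherwise we are in case (b), and $M[h]$ has an orthonormal basis $e,e'$, where $e$ comes from $f$ and $e'$ from $f\up$. By Lemma~\ref{lem:local}(1), $Q_D(f)$ has an endomorphism that acts as $u$ at $f$ and as $0$ at $f\up$. It induces an endomorphism $x$ of $M$ with $xe=ue$ and $xe'=0$.

Call $C_h$ \emph{split} if it is the sum of its intersections with the two coordinate lines. In that case it has a basis consisting of $e$ or $u^{-1/2}e$, together with $e'$ or $u^{-1/2}e'$.

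Suppose that $C_h$ is not split. Since it is stable under $x$, there are nonzero scalars $a,b$ such that
\[
C_h=D(ae+be')+D\,uae,\qquad
C_h^\vee=D\,u^{-1}(a^{-1}e-b^{-1}e')+D\,a^{-1}e .
\]
By Lemma~\ref{lem:local}(2), the form $u(\ ,\ )$ is integral on $C_h$ and the form $(\ ,\ )$ is integral on $C_h^\vee$. Consequently $a^2$ has valuation $-1$ or $-2$, and so does $b^2$ by symmetry. Moreover
\[
u(a^2+b^2)\in D,\qquad u^{-2}(a^{-2}+b^{-2})\in D.
\]
If one of the two valuations is $-2$, the first condition gives $b^2/a^2\equiv-1\pmod u$. If both are $-1$, the second condition gives the same congruence. Thus $C_h$ has the basis
\begin{equation}\label{eq:nonsplit}
w=u^{-k/2}(e\pm\sqrt{-1}\,e'),\qquad xw=u^{1-k/2}e,\qquad k\in\{1,2\}.
\end{equation}
We have $C_h^\vee=C_h$ for $k=1$ and $C_h^\vee=uC_h$ for $k=2$. In both cases the nondegenerate form on $C_h/u$ satisfies $(w,w)=(xw,xw)=0$ and $(w,xw)=1$.

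Now consider the isometry of Lemma~\ref{lem:local}(3). If its source has dimension one, neither $C_h$ nor $C_{h\up}$ is of the form \eqref{eq:nonsplit}. Its source and target are then spanned by basis vectors of norm one, which it matches up to sign.

If its source has dimension two, it is an isometry $C_h/u\to C_{h\up}/u$. By naturality it commutes with $x$ and matches the lines defined by the subobject $\Theta Z(f\up)$. Since $C_h$ is exact, these lines are the reductions of the intersections of the lattices with the $e'$-axis. Such a line is isotropic exactly in the nonsplit case. So either both lattices are split or neither is. If both are split, the isometry matches the orthonormal bases up to signs. If neither is, commutation with $x$ shows that its matrix in the bases \eqref{eq:nonsplit} has the form $s+s'x$. It is an isometry only if $s=\pm1$ and $s'=0$.

The chosen bases therefore decompose the lattices and edge maps of $M$ into copies of \eqref{eq:standard} and of its one-dimensional analogue. Lemma~\ref{lem:local}(1) gives the required isomorphism, and its entries are read off from the bases.
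\end{proof}

\section{The comparison theorem}\label{sec:comparison}

\subsection{Generation by a bounded number of admissible functors}

\begin{Lemma}\label{lem:path}
There is a constant $c$ with the following property. Every $Q_S(f)$ is a summand of an object
\begin{equation}\label{eq:word}
M=\Theta_k\cdots\Theta_1M_0,\qquad k\le c,
\end{equation}
where the $\Theta_j$ are admissible and $M_0$ is a multiplicity-free projective with at most $c$ nonzero stalks.
\end{Lemma}

\begin{proof}
Let $x_1(g),\dots,x_r(g)\in\mathbb F_p$ be the coordinates of $g+\rho$. Call $g$ \emph{$s$-generic} if none of the elements $2x_a(g)$ and $x_a(g)\pm x_b(g)$, $a\ne b$, is congruent to an integer in $[-s,s]$.

For $\beta$ not isotropic, $g\dn+\rho$ is congruent modulo $p$ to the reflection of $g+\rho$ in $\beta$. For $\beta$ isotropic and $g$ $0$-generic, $g\dn$ is undefined. Hence, on the class of a $0$-generic weight, the vector $(x_a)$ changes only by signed permutations. In particular, being $s$-generic is a property of classes.

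A nonzero step out of an $s$-generic class, $s\ge2$, ends in an $(s-2)$-generic class. Such a step is thin. Indeed, suppose that $g+\gamma$ and $g+\gamma'$ lie in the same class, where $\gamma,\gamma'$ are weights of $V$. The signed permutation relating them is trivial because $g$ is $2$-generic, and so $\gamma=\gamma'$.

We next construct $M_0$. Fix a weight $\nu$, independent of $p$, whose coordinates are large and decrease with large gaps. Let $\Delta(\nu)$ be the Weyl module of $G_0^\circ$. By \eqref{eq:chZ}, the multiplicity of $Z(g)$ in the projective module $\Ind(\St\otimes\Delta(\nu))$ is the coefficient of $e^{g-\theta}$ in $\Pi\ch\Delta(\nu)$. In this product the exponents of maximal Euclidean length form the Weyl group orbit of $\nu+\rho_1$, and each has coefficient one. Note that $g-\theta\equiv g+\rho\pmod p$. For large $p$ the weight $\theta+\nu+\rho_1$ is $0$-generic, and only exponents of maximal length contribute to its class. Hence some $Q(f_*)$ is multiplicity-free, with a bounded number of stalks. Shifting the grading shows that the same holds for $Q(f_0)$ whenever $f_0\in f_*+pX$.

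Fix linearly independent weights $\nu_1,\dots,\nu_r$ of highest weight vectors in tensor powers $V^{\otimes d_i}$, such that the coordinates of each $\nu_i$ are positive and distinct. They can be chosen independently of $p$, among the highest weights of polynomial representations of the Levi subalgebra $\mathfrak{gl}(n|l)$ \cite{BR}. Put $d=\max d_i$. For every $g$, the module $L(g+\nu_i)$ is a composition factor of $V^{\otimes d_i}\otimes L(g)$. Therefore $Q(g)$ is a summand of $V^{\otimes d_i}\otimes Q(g+\nu_i)$, and hence of the image of $Q(g+\nu_i)$ under some composite of $d_i$ steps. These steps are thin if $g+\nu_i$ is $2d$-generic.

For large $p$, the $\nu_i$ form a basis of $X/pX$. Choose $0\le j_i<p$ with $f_0=f+\sum j_i\nu_i\in f_*+pX$. Pass from $f_0$ to $f$ by subtracting $\nu_1$ a total of $j_1$ times, then $\nu_2$ a total of $j_2$ times, and so on. On each of these $r$ segments, each function $2x_a$ or $x_a\pm x_b$ takes any given value at most once. Hence the number of weights on the path that are not $2d$-generic is bounded by a constant. So is the number of steps that are not thin. Composing consecutive thin steps gives \eqref{eq:word} over $\kk$, with $M_0=Q(f_0)$, and direct summands lift to $S$.
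\end{proof}

\subsection{Finitely many models}

Let $\Lambda=\Z[\frac12,\sqrt{-1},\sqrt2]$, and choose an embedding $\Lambda\subseteq\OO$.

\begin{Prop}\label{prop:finite}
There is a finite set of module-finite $\Lambda$-algebras, independent of $p$, such that for every $M$ as in \eqref{eq:word} one of them, say $\overline H$, satisfies
\[
\End(M\otimes_S\OO)\cong\overline H\otimes_\Lambda\OO .
\]
\end{Prop}

\begin{proof}
Let $R\subseteq S$ be the symmetric algebra of $X$ over $\Lambda$. Put
\[
R'=R[\sqrt{u_\beta}\mid\beta\in\Phi],\qquad S'=S\otimes_RR',\qquad v=\prod_{\beta\in\Phi}u_\beta .
\]
The ring $R'$ is a domain, independent of $p$. It is finite and free over $R$, and $S'$ is flat over $R'$.

We first claim that $\Frac(R'/\mathfrak p)\otimes_{R'}S'$ is a domain for each prime $\mathfrak p$ of $R'$ that is minimal over some $u_\beta$. By Kummer theory, it suffices to show that a product of forms $u_\gamma$, $\gamma\in\Phi\setminus\{\beta\}$, which is a square in $\Frac(S/u_\beta)$ is already a square in $\Frac(R/u_\beta)$. These forms are prime elements of the unique factorization domain $S/u_\beta$. Two of them are associated only if their ratio is $\pm2^j$, which is a square in $\Lambda$. This proves the claim. In particular, the minimal primes $\mathfrak p$ of $vR'$ correspond bijectively to the minimal primes $\mathfrak P$ of $vS'$.

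Polarize $M_0$. Its nonzero stalks and the nonzero spaces $\Theta_j[f,h]$ are free $S^\emptyset$-modules of rank one with unimodular forms. A unit of $S^\emptyset$ is a unit of $S$ times a monomial in the $u_\beta$, and every unit of $S$ is a square. Hence all these modules have unit vectors over $S'[v^{-1}]$. By \eqref{eq:stalks} we obtain orthonormal bases of the stalks of $M$. Put $H=\End(M)\otimes_SS'$. Then
\[
H[v^{-1}]=\mathsf{Mat}(S'[v^{-1}]),
\]
where $\mathsf{Mat}$ denotes a product of matrix algebras of total size at most $c(\dim V)^c$.

Let $\mathfrak P$ be minimal over $u_\beta$. The ring $S'_{\mathfrak P}$ is obtained from an unramified extension of $S_{(u_\beta)}$ by adjoining $\sqrt{u_\beta}$. So it has a faithfully flat extension $D[\sqrt{u_\beta}]$, where $D$ is a local ring at $\beta$. Apply Proposition~\ref{prop:rigid}(a) to $M_0\otimes D$. Then apply the functors $\Theta_j$ in turn, using the naturality of \eqref{eq:stalks} and Proposition~\ref{prop:rigid}(b). We obtain an isomorphism from a sum of objects $Q_D(h)$ to $M\otimes D$. Its matrices are products of at most $c+1$ matrices of bounded size, with entries as in that proposition.

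By Lemma~\ref{lem:local}(1) and \eqref{eq: standard}, the endomorphism algebra of a sum of objects $Q_D(h)$ is spanned by explicit matrices over $\Z[\sqrt{u_\beta}]$. These depend only on which of the weights $h$ and $h\up$ coincide. It follows that
\[
H_{\mathfrak P}=H(\mathfrak p)\otimes_{R'_{\mathfrak p}}S'_{\mathfrak P},
\]
where $H(\mathfrak p)$ is an $R'_{\mathfrak p}$-order in $\mathsf{Mat}(\Frac R')$ taken from a finite list that does not depend on $p$.

Let $H_0$ be the kernel of
\[
\mathsf{Mat}(R'[v^{-1}])\longrightarrow\bigoplus_{\mathfrak p}\mathsf{Mat}(\Frac R')/H(\mathfrak p).
\]
Since $R'$ is Cohen--Macaulay, $H_0$ is a module-finite $R'$-algebra. There are finitely many possibilities for it. Tensor the displayed map with the flat algebra $S'$. The $\mathfrak p$-term is a union of successive extensions of $\Frac(R'/\mathfrak p)$. By the claim, after tensoring it embeds into its localization at $\mathfrak P$. Hence $H_0\otimes_{R'}S'$ consists of the elements of $H[v^{-1}]$ that lie in every $H_{\mathfrak P}$. This set equals $H$, because $H$ is free over the Cohen--Macaulay ring $S'$.

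Finally, set all $\sqrt{u_\beta}$ equal to zero. The corresponding quotients of $R'$ and $S'$ are $\Lambda$ and $\OO$, and we take $\overline H=H_0\otimes_{R'}\Lambda$.
\end{proof}

\subsection{Completion of the comparison}\label{ss:proofA}

\begin{Theorem}\label{thm:indec}
For large $p$, the object $Q_\OO(f)$ remains indecomposable over every field extension of $\KK$.
\end{Theorem}

\begin{proof}
After inverting a suitable integer, each of the finitely many algebras $\overline H$ has a nilpotent ideal whose quotient is a projective separable algebra. Take $p$ prime to this integer. The ring $\OO$ is complete with algebraically closed residue field. Hence $\overline H\otimes\OO$ has a nilpotent ideal whose quotient is a product of matrix algebras over $\OO$. Its primitive idempotents therefore remain primitive over every extension of $\KK$. Now apply Lemma~\ref{lem:path} and Proposition~\ref{prop:finite}.
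\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The object $Q_\OO(f)\otimes\KK$ is projective and indecomposable, and it maps onto $Z_\KK(f)$. So it is $Q_\KK(f)$. Thus $Q(f)$ and $Q_\KK(f)$ have the same $Z$-flag multiplicities, and reciprocity gives the first equality. The decomposition matrices are unitriangular, and $\ch Z(g)=\ch Z_\zeta(g)$. The second equality follows.
\end{proof}

\section{Projective modules and the Brauer category}\label{sec:brauer}

We regard $G$-modules as finite-dimensional modules over the Harish-Chandra pair $(G_0,\g)$ \cite{Mas}, with parity given by the action of $(1,-1)\in G_0$. Let $\det$ be the nontrivial character of $G/G^\circ$.

Let $\cB(\omega)$ be the additive idempotent completion of the Brauer category over $\kk$, with generating object $\sV$ and loop value $\omega$. Whenever $m'-2n'\equiv\omega\pmod p$, there is a symmetric monoidal functor $\sF_{m'|2n'}$ from $\cB(\omega)$ to the category of $OSp(m'|2n')$-modules. Put $\sF=\sF_{m|2n}$. A morphism is called \emph{Brauer} if it lies in the image of $\sF$.

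\subsection{Fullness on a tensor ideal}

Consider the grading $\mathfrak{gl}(V)=\mathfrak a_{-1}\oplus\mathfrak a_0\oplus\mathfrak a_1$, where $\mathfrak a_1=\Hom(V_{\bar1},V_{\bar0})$. Let $\mathsf K\in\cB(m-2n)$ be the image of a Young idempotent for the rectangle with $m$ rows of length $2n+2$. In characteristic zero, the corresponding summand of a tensor power of $V$ is a typical Kac module for $\mathfrak{gl}(V)$ \cite{BR}. The same is therefore true of $K=\sF(\mathsf K)$ for large $p$. Thus $K$ is induced from a line $K^+$ stable under $\mathfrak a_0\oplus\mathfrak a_1$, and also from a line $K^-$ stable under $\mathfrak a_0\oplus\mathfrak a_{-1}$. These lines have characters
\[
K^+={\det}_{V_{\bar0}}^{2n+2},\qquad K^-={\det}_{V_{\bar0}}^{2}\otimes{\det}_{V_{\bar1}}^{m}.
\]
Both are trivial on $G_0$. The space $\g_{\bar1}$ is complementary to each of $\mathfrak a_{\pm1}$ in the odd part of $\mathfrak{gl}(V)$. By the tensor identity, for every $G$-module $Y$ we have
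\begin{equation}\label{eq:tensorid}
K\otimes Y=\Ind(K^+\otimes Y)=\Ind(K^-\otimes Y).
\end{equation}

\begin{Prop}\label{prop:full}
For all objects $Y,Y'$ of $\cB(m-2n)$, every $G$-homomorphism $K\otimes\sF Y\to\sF Y'$ is Brauer.
\end{Prop}

\begin{proof}
Let $\psi$ be a $G_0$-homomorphism between $G$-modules. By \eqref{eq:tensorid}, $1_{K^+}\otimes\psi$ extends uniquely to a $G$-homomorphism $\widetilde\psi$ between their tensor products with $K$. By uniqueness, this operation respects composition and tensoring with identity maps on the right. Moreover, $\widetilde\psi=1_K\otimes\psi$ if $\psi$ is $G$-linear.

Let $P$ be the projection of $V$ onto $V_{\bar0}$. We show that $\widetilde P$ is Brauer. The Casimir tensor of $\mathfrak{gl}(V)$ acts on $K\otimes V$ as a sum of transpositions. It acts on $K\otimes V^*$, up to sign, as a sum of cup--cap operators. Both operators are Brauer after identifying $V^*$ with $V$. The odd terms of the Casimir tensor kill the subspaces
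\[
K^+\otimes V_{\bar0},\qquad K^-\otimes V_{\bar1},\qquad K^+\otimes V_{\bar1}^*,\qquad K^-\otimes V_{\bar0}^*,
\]
and the even terms act on them by $2n+2$, $-m$, $0$ and $-2$, respectively. By \eqref{eq:tensorid} and a count of dimensions, the spectral projections give Brauer idempotents $a,b$ of $K\otimes V$ with
\[
\begin{aligned}
\operatorname{im}a&=\Ind(K^+\otimes V_{\bar0}),&\ker a&=\Ind(K^-\otimes V_{\bar1}),\\
\operatorname{im}b&=\Ind(K^+\otimes V_{\bar1}),&\ker b&=\Ind(K^-\otimes V_{\bar0}).
\end{aligned}
\]
The two images intersect trivially, and so do the two kernels. Hence $a-b$ is invertible, and its inverse is a polynomial in $a-b$. The identity $1=a(a-b)^{-1}-b(a-b)^{-1}$ shows that $\widetilde P=a(a-b)^{-1}$. So $\widetilde P$ is Brauer.

By the first fundamental theorems for $O_m$ and $Sp_{2n}$ in odd characteristic \cite{DCP}, the $G_0$-homomorphisms between tensor powers of $V$ are generated by $P$, cups, caps and crossings. Conjugation by crossings moves $P$ to the first tensor factor. Therefore $\widetilde\psi$ is Brauer for every such homomorphism $\psi$. In particular, $1_K\otimes\psi$ is Brauer for every $G$-homomorphism $\psi:K\otimes\sF Y\to\sF Y'$. Precompose it with the crossing of the two copies of $K$ and take the partial trace over the first copy. The result is $\psi$.
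\end{proof}

\subsection{Bounded modules}

Let $\widetilde G_0=\operatorname{Spin}_m\times Sp_{2n}$ if $m\ge3$, and let $\widetilde G_0=G_0^\circ$ otherwise. A module over $(\widetilde G_0,\g)$ is \emph{restricted} if it is simple over $u(\g)$. We use the notation $L(\mu)$ and $Q(\mu)$ also for spin weights $\mu$; these modules are obtained from $G_1T$-modules by shifting the grading. The following form of Steinberg's theorem is standard; compare \cite{SW}.

\begin{Lemma}\label{lem:steinberg}
Every simple $u(\g)$-module extends to a restricted module. Every simple $G^\circ$-module has the form $L(\mu)\otimes E^{(1)}$, with $L(\mu)$ restricted and $E$ a simple $\widetilde G_0$-module.
\end{Lemma}

\begin{proof}
The connected group $G_0^\circ$ stabilizes the annihilator of a simple $u(\g)$-module $L$, so it acts on $\End_\kk(L)$. The resulting projective representation lifts to $\widetilde G_0$. Its differential differs from the given action by a restricted character of $\g_{\bar0}$. This character is zero if $m\ne2$, and it can be removed by twisting if $m=2$. If $L$ occurs in a simple $G^\circ$-module $L'$, then $\Hom_{u(\g)}(L,L')$ is a Frobenius twist $E^{(1)}$. Evaluation $L\otimes E^{(1)}\to L'$ is injective, hence bijective, and $E$ is simple.
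\end{proof}

Fix a constant $C$, which may be enlarged finitely many times. A module is \emph{bounded} if all coordinates of its weights have absolute value at most $Cp$. Restricted modules are bounded, since they are quotients of baby Verma modules and have Weyl group invariant characters. For $m=2$ this requires a twist so that the last coordinate of $\mu$ has absolute value less than $p$, and we make this twist.

If $M,M'$ are bounded $G$-modules, then $\Hom_{u(\g)}(M,M')$ is the Frobenius twist of a $G_0$-module whose weights have coordinates at most $2C$ in absolute value. For large $p$ it is semisimple by the linkage principle. Thus an exact sequence of bounded $G$-modules splits if it splits over $u(\g)$. The same holds for $G_0$ and its two factors. In particular, a bounded $G_0$-module that is projective over $u(\g_{\bar0})$ is projective and injective among bounded modules, and so it is tilting over $G_0^\circ$.

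A bounded simple $G$-module $L$ is a quotient of $\Ind(\Ind_{G_0^\circ}^{G_0}(\St\otimes\St)\otimes L)$. Let $P(L)$ be an indecomposable summand of this module that maps onto $L$. It is projective among bounded modules, so its head is $L$. Its head over $u(\g)$ is a semisimple $G$-module by the preceding paragraph. Hence $P(L)$ is also the projective cover of $L$ as a $G_1T$-module.

\begin{Defn}\label{def:reduced}
A simple $G$-module $L$ is \emph{reduced} if it has a $G^\circ$-constituent $L(\mu)\otimes E^{(1)}$ as in Lemma~\ref{lem:steinberg}, where the highest weight of $E$ is $0$, $\frac12(\varepsilon_1+\dots+\varepsilon_l)$, $\varepsilon_1+\dots+\varepsilon_l$, or a $\sigma$-conjugate of one of these. Let $\gamma$ be the lowest weight of $E$. Replacing the constituent by its $\sigma$-conjugate if necessary, we assume that the last coordinate of
\[
(\xi\,|\,\eta):=2\theta-\mu-p\gamma
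\]
is nonnegative.
\end{Defn}

\begin{Lemma}\label{lem:top}
Let $L$ be reduced. Then $(\xi|\eta)$ is a weight of $P(L)$, and every weight of $P(L)$ is at most $(\xi|\eta)$ or $\sigma(\xi|\eta)$. Moreover, $(\xi|\eta)-(p-1)\rho_0$ is dominant for $G_0^\circ$. In particular, $\xi$ and $\eta$ are partitions with distinct nonzero parts, and $\xi_n\ge p-1$.
\end{Lemma}

\begin{proof}
By reciprocity, the minimal weights $g$ for which $Z(g)$ occurs in $P(L)$ are $\mu+p\gamma$ and its $\sigma$-conjugate. The character of a $G_0$-module is invariant under negation of the weights. By \eqref{eq:chZ}, the $Z$-flag multiplicities are therefore invariant under $g\mapsto2\theta-g$. This gives the first two assertions. The quotient $\ch P(L)/\ch\St$ is invariant under the Weyl group, so its maximal weights are dominant.
\end{proof}

\subsection{Layers of symplectic tilting modules}

We use the standard theory of tilting modules \cite{Don93}, \cite[II.E]{Jan}. For $N>n$, consider the Levi subgroup $\mathsf L=GL_n\times Sp_{2N-2n}$ of $Sp_{2N}$. For a weight $\nu$ put $\deg\nu=\nu_1+\dots+\nu_n$. For a module $Y$, let $Y_j$ be the sum of its weight spaces of degree $j$. The next lemma is in the spirit of the induction of Kazhdan--Lusztig cells \cite{Geck}.

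\begin{Lemma}\label{lem:layers}
Let $\cN$ be a thick tensor ideal of $\Tilt(\mathsf L)$, let $Y=T(\kappa)$, and let $a\le\deg\kappa$. Suppose that $\nu_n-\nu_{n+1}\ge\deg\kappa-a$ for all dominant weights $\nu$ of $Y$ with $\deg\nu\ge a$. If $Y_{\deg\kappa}\in\cN$, then $Y_a\in\cN$.
\end{Lemma}

\begin{proof}
Let $Y^{\le j}$ be the largest submodule of $Y$ whose weights have degree at most $j$, and put $I_j=(Y^{\le j})_j$. The quotient $Y^{\le j}/Y^{\le j-1}$ has a good filtration with factors $\nabla(\nu)$, $\deg\nu=j$, and $I_j$ has a good $\mathsf L$-filtration. The vectors in $I_j$ are fixed by the unipotent radical $U$ of the positive parabolic subgroup.

Projection onto degree $j$ induces an injection $Y^{\le j}/Y^{\le j-1}\to I_j\otimes\kk[U]$. By Weyl's character formula, $\ch\nabla(\nu)$ and $\ch\nabla_{\mathsf L}(\nu)\ch\kk[U]$ agree in degrees at least $\deg\nu-(\nu_n-\nu_{n+1})$. So the injection is bijective in degrees at least $a$. Hence, for $j\ge a$, the module $Y_j/I_j$ is filtered by the modules $(I_i\otimes\kk[U])_j$ with $i>j$.

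Consider the monoidal triangulated functor
\[
\Psi:D^b(\operatorname{Rep}\mathsf L)=K^b(\Tilt\mathsf L)\longrightarrow K^b(\Tilt\mathsf L/\cN).
\]
We prove by downward induction on $j\ge a$ that $Y_j\in\cN$ and $\Psi(I_j)=0$. For $j=\deg\kappa$ this is the hypothesis. Let $j<\deg\kappa$. By induction, $\Psi(Y_j/I_j)=0$, so $I_j\to Y_j$ becomes an isomorphism under $\Psi$. The module $I_j$ has a finite left resolution by tilting modules. Its term in degree zero therefore maps onto $Y_j$ by a map that splits modulo $\cN$. Thus $Y_j$ has an endomorphism $\phi$, with image in $I_j$, that is congruent to the identity modulo $\cN$. Apply this to the contravariant dual of $Y$, which is isomorphic to $Y$, and transpose. We obtain an endomorphism $\psi$ of $Y_j$, congruent to the identity, that factors through the coinvariants of the opposite unipotent radical.

Suppose that $Y_j$ has a summand $T_{\mathsf L}(\nu)\notin\cN$. The component of $\psi\phi$ on this summand is an automorphism. Its highest weight vector and the dual functional then give maps $\Delta(\nu)\to Y\to\nabla(\nu)$ with nonzero composite. Both maps factor through $T(\nu)$, so $T(\nu)$ is a summand of $Y$. This is impossible, since $\deg\nu<\deg\kappa$. Hence $Y_j\in\cN$, and $\Psi(I_j)\cong\Psi(Y_j)=0$.
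\end{proof}

\subsection{Identification of the Brauer object}

For a $p$-regular partition $\lambda$ of $d$, let $e_\lambda\in\kk\mathfrak S_d$ be a primitive idempotent belonging to the simple module $D^\lambda$. The object $e_\lambda\sV^{\otimes d}$ has a unique indecomposable summand $R(\lambda)$ that is not a summand of a smaller tensor power. Every indecomposable object arises in this way, since $\kk\mathfrak S_d$ is the quotient of the Brauer algebra by its cup--cap ideal.

On an even space, $e_\lambda$ cuts out the tilting module of highest weight $\lambda$ for the general linear group. On an odd space it cuts out the one of highest weight $\sM\lambda$. The functors $\sF_{m'|0}$ and $\sF_{0|2N}$ are full, and they are faithful on given objects when the dimension is large \cite{DCP}. Consequently:
\begin{itemize}
\item If $\lambda$ has at most $m'/2$ parts, then $\sF_{m'|0}R(\lambda)$ is indecomposable and has $\lambda$ as a maximal weight.
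\item For large $N$, the object $R'(\kappa):=R(\sM\kappa)$ satisfies $\sF_{0|2N}R'(\kappa)=T(\kappa)$.
\end{itemize}

The assignment $\sV\mapsto\sV\oplus V_{\bar1}$ defines a symmetric monoidal functor $R\mapsto(R_\gamma)_{\gamma\in\Z^n}$ from $\cB(m-2n)$ to $\Z^n$-graded objects of $\cB(m)$. The $\gamma$-weight spaces of $\sF R$ and $\sF_{0|2N}R$, for the torus of $Sp_{2n}$, are $\sF_{m|0}R_\gamma$ and $\sF_{0|2N-2n}R_\gamma$. Write $\kappa=(\kappa_{\le n},\kappa_{>n})$, where $\kappa_{\le n}$ consists of the first $n$ parts. Truncation of tilting modules to Levi subgroups gives
\begin{equation}\label{eq:levi}
T(\kappa)_{\deg\kappa}=T(\kappa_{\le n})\boxtimes T(\kappa_{>n}),\qquad R'(\kappa)_{\kappa_{\le n}}=R'(\kappa_{>n}).
\end{equation}

Since $2N-2n\equiv-m\pmod p$, for large $N$ there is a nilpotent element $e\in\mathfrak{sp}_{2N-2n}$ with $m$ Jordan blocks of size $p-1$ and all other blocks of size $p$. For $R\in\cB(m)$ we have
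\begin{equation}\label{eq:negligible}
\sF_{m|0}R=0\quad\Longleftrightarrow\quad \sF_{0|2N-2n}R\text{ is projective over }\kk[e]/(e^p).
\end{equation}
Indeed, semisimplification is a symmetric monoidal functor from $\kk[e]/(e^p)$-modules to the Verlinde category \cite{Ost}. It kills exactly the projective modules and sends a block of size $p-1$ to an odd line. It therefore sends the purely odd natural module to an even $m$-dimensional quadratic space. So its composite with $\sF_{0|2N-2n}$ is the functor underlying $\sF_{m|0}$.

\begin{Prop}\label{prop:label}
Let $L$ be reduced. Then $(\xi,\sM\eta)$ is a $p$-regular partition, and $\sF R'(\xi,\sM\eta)$ is isomorphic to $P(L)$ or to $P(L\otimes\det)$.
\end{Prop}

\begin{proof}
Put $M=P(L)$. Call a product $\Sym^{b_1}\otimes\dots\otimes\Sym^{b_k}$ \emph{short} if all $b_i<p$ and $k$ is at most a suitable constant.

Every bounded simple $O_m$-module is a composition factor of a short product of symmetric powers of $V_{\bar0}$. Indeed, it occurs in a polynomial $GL_m$-module whose highest weight has parts at most $Cp+1$, hence in a product of $m$ symmetric powers of these degrees. Each such power is a quotient of a short product. An extension of the Steinberg module to $O_m$ is therefore a summand of a short product, being projective and injective among bounded modules. The projective cover of a bounded simple module $L'$ is a summand of $\St\otimes(\St\otimes L')$, hence of $\St\otimes L''$ for some bounded simple $L''$. So it too is a summand of a short product.

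Since $M$ is projective among bounded modules, it is a summand of $\Ind(M|_{G_0})$. Hence it is a summand of $\Ind(T(\xi')\boxtimes M')$ for some indecomposable summand $T(\xi')\boxtimes M'$ of $M|_{G_0}$. Here $M'$ is a summand of a short product. The partition $\xi'$ has distinct parts, because $T(\xi')$ is projective over the Frobenius kernel. Its partial sums are at most those of $\xi$, by Lemma~\ref{lem:top}. By \eqref{eq:tensorid}, $M$ is a summand of the image under $\sF$ of
\[
\mathsf K\otimes e_{\sM\xi'}\sV^{\otimes|\xi'|}\otimes\Sym^{b_1}\sV\otimes\dots\otimes\Sym^{b_k}\sV,
\]
with the last $k$ factors forming a short product. Proposition~\ref{prop:full} shows that $M=\sF R'(\kappa)$ for some summand $R'(\kappa)$ of this object.

The functor $\sF_{0|2N}$ sends each $\Sym^b\sV$ to an exterior power, whose weights have coordinates $0$ and $\pm1$. Hence there is a constant $c$ such that all weights $\nu$ of $T(\kappa)$ satisfy
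\[
\nu_1+\dots+\nu_j\le\xi_1+\dots+\xi_j+c\qquad(j\le n+1),
\]
where $\xi_{n+1}=0$. Thus $\deg\kappa-|\xi|\le c$. If $\deg\nu\ge|\xi|$, then also $\nu_n\ge\xi_n-c$ and $\nu_{n+1}\le c$. Since $M_\xi\ne0$, we have $R'(\kappa)_\xi\ne0$, and so $\deg\kappa\ge|\xi|$. For large $p$ we have $\xi_n\ge p-1\ge3c$. The numerical hypothesis of Lemma~\ref{lem:layers} therefore holds with $a=|\xi|$.

Take for $\cN$ the tilting modules that are projective over $\kk[e]/(e^p)$. By \eqref{eq:negligible} and $M_\xi\ne0$, we have $T(\kappa)_{|\xi|}\notin\cN$. Lemma~\ref{lem:layers} gives $T(\kappa)_{\deg\kappa}\notin\cN$. By \eqref{eq:levi} and \eqref{eq:negligible}, $M_{\kappa_{\le n}}\ne0$. The partial sums of $\kappa_{\le n}$ are then at most those of $\xi$, by Lemma~\ref{lem:top}. The reverse inequalities hold because $R'(\kappa)_\xi\ne0$. Hence $\kappa_{\le n}=\xi$ and $M_\xi=\sF_{m|0}R'(\kappa_{>n})$.

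Now $M_\xi$ and $\sF_{m|0}R(\eta)$ are indecomposable $O_m$-modules, and both have the summand $T(\eta)$ over $SO_m$. So they are isomorphic, possibly after tensoring with $\det$. If this twist is needed, repeat the argument with $L\otimes\det$ in place of $L$. Fullness of $\sF_{m|0}$ then gives $R'(\kappa_{>n})\cong R(\eta)$, that is, $\kappa_{>n}=\sM\eta$.
\end{proof}

\section{The Kazhdan--Lusztig formula}\label{sec:formula}

\subsection{BMW algebras at a root of unity}

Put $\omega=m-2n$. Let $\mathcal W_d$ be the BMW algebra on $d$ strands with parameters $q$ and $q^{\omega-1}$. It is free with a basis indexed by Brauer diagrams, and it specializes to the Brauer algebra at $q=1$. The $R$-matrix, cup and cap of the vector representation define an action of $\mathcal W_d$ on the $d$-th tensor power that commutes with the quantum supergroup \cite{LZZ}. These matrices are regular at $q^{1/2}=1$. For large $p$ we therefore obtain an action of $\mathcal W_d(\OO)$, with $q=\zeta$, on $V_\OO^{\otimes d}$. Modulo $\pi$ it is the action given by $\sF$.

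Let $N>d$ be even with $2N\equiv\omega\pmod p$, and let $U_\zeta$ be Lusztig's quantum group of $\mathfrak{so}_{2N}$, with vector representation $V_N$. The same algebra $\mathcal W_d(\OO)$ acts on $V_N^{\otimes d}$. It is isomorphic to $\End_{U_\zeta}(V_N^{\otimes d})$, because this holds modulo $\pi$ \cite{DCP}. By Soergel's character formula \cite{Soe97,Soe98}, which rests on \cite{KL,KT}, the tilting modules of $U_\zeta$ satisfy
\begin{equation}\label{eq:soergel}
(T_\zeta(\lambda):\nabla_\zeta(\nu))=n_{\nu,\lambda};
\end{equation}
see also \cite{RS}. We use type $D_N$ with $N$ even because the equivalence of \cite{KL} then holds with no lower bound on $p$ in terms of $N$.

\begin{Lemma}\label{lem:universal}
For every idempotent $e\in\mathcal W_d(\overline\KK)$,
\[
\ch\bigl(eV_{\overline\KK}^{\otimes d}\bigr)=\sum_\nu\bigl(eV_N^{\otimes d}:\nabla_\zeta(\nu)\bigr)\,\osc_\nu .
\]
\end{Lemma}

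\begin{proof}
Let $W(\nu)$ be the cell modules of $\mathcal W_d$. We claim that
\begin{equation}\label{eq:K0}
\sum_{\gamma\in X}[(V^{\otimes d})_\gamma]\,e^\gamma=\sum_\nu[W(\nu)]\,\osc_\nu ,
\end{equation}
with coefficients in the Grothendieck group of $\mathcal W_d$.

First take $q=1$ in characteristic zero. For $t\in T$ and a Brauer diagram $b$, the supertrace of $tb$ is a universal monomial in $\omega$ and the supertraces of the powers of $t$. So the equality of traces follows from the case of large orthogonal groups, as in \cite{BSR}, and it implies \eqref{eq:K0}. Over $\mathbb C[[q-1]]$, the algebra $\mathcal W_d$ is a trivial deformation of the Brauer algebra \cite{LM}. Hence the decomposition map from generic $q$ to $q=1$ is bijective, and \eqref{eq:K0} holds for generic $q$. Specialization gives \eqref{eq:K0} at $q=\zeta$.

It follows that $\ch(eV^{\otimes d})=\sum_\nu\dim(eW(\nu))\,\osc_\nu$. The same identity for $V_N$ gives $\dim eW(\nu)=(eV_N^{\otimes d}:\nabla_\zeta(\nu))$.
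\end{proof}

\subsection{The character formula}

\begin{Theorem}\label{thm:formula}
Let $p$ be sufficiently large. Let $L$ be a reduced simple $G$-module, let $(\xi|\eta)$ be as in Definition~\ref{def:reduced}, and put $\lambda=\sM(\xi,\sM\eta)$. Then the projective cover of $L$ as a $G_1T$-module has character
\[
\ch P(L)=\sum_\nu n_{\nu,\lambda}\,\osc_\nu .
\]
\end{Theorem}

\begin{proof}
Twisting by $\det$ does not change characters, so we may assume that $P(L)=\sF R(\lambda)$ by Proposition~\ref{prop:label}. Put $d=|\lambda|$, and lift the idempotent defining $R(\lambda)$ to $e\in\mathcal W_d(\OO)$. Over $\overline\KK$, write $e=\sum_je_j$ as a sum of orthogonal primitive idempotents, and put $M_j=e_jV_{\overline\KK}^{\otimes d}$.

We first show that only one $M_j$ is nonzero. The object $eV_\OO^{\otimes d}$ is free over $\OO$ and has projective reduction. So it is $\bigoplus Q_\OO(f)$, where $f$ runs through the highest weights of the $G_1T$-composition factors of $L$. By Theorem~\ref{thm:indec}, each $M_j$ is a sum of some of the objects $Q_\OO(f)\otimes\overline\KK$. Up to $\sigma$, the weights $f$ differ by elements of $pX$ with zero $\delta$-part. Lemma~\ref{lem:top} therefore shows that every nonzero $M_j$ has a weight with $\delta$-part $\xi$.

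The spaces $(M_j)_\xi$ are tilting modules for the quantum group of the Levi subalgebra $\mathfrak{so}_m$. Their characters are $\sigma$-invariant by Lemma~\ref{lem:universal}. By the proof of Proposition~\ref{prop:label}, these characters add up to
\[
\ch\sF_{m|0}R(\eta)=\sum_{\eta'\in\{\eta,\sigma\eta\}}\ch T(\eta').
\]
The weight $\eta$ is bounded, and it is the sum of the Steinberg weight of $\mathfrak{so}_m$ and a dominant weight. For such weights and large $p$ we have $\ch T(\eta)=\ch T_\zeta(\eta)$. This follows from \cite{AJS} and the tensor product theorems for modular and quantum tilting modules \cite{Don93,And}. Hence exactly one $(M_j)_\xi$ is nonzero, and so exactly one $M_j$ is nonzero.

The tilting module $eV_N^{\otimes d}$ has the character of $\sF_{2N|0}R(\lambda)$, in which $\lambda$ is a maximal weight. Hence $e_jV_N^{\otimes d}=T_\zeta(\lambda)$ for some $j$. By Lemma~\ref{lem:universal} and \eqref{eq:soergel}, $\ch M_j=\sum_\nu n_{\nu,\lambda}\osc_\nu$. It remains to show that this sum is nonzero.

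Its part of total degree $d$ in the variables $x$ and $y$ is
\[
\sum_{|\nu|=d}n_{\nu,\lambda}\,hs_\nu(y_1,\dots,y_l\,|\,x_1,\dots,x_n),
\]
where $hs_\nu$ is the hook Schur function. This function has nonnegative coefficients, and it is nonzero when $\nu_{l+1}\le n$ \cite{BR}. Truncation to the Levi subalgebra $\mathfrak{gl}_N$ identifies $n_{\nu,\lambda}$, for $|\nu|=d$, with the decomposition number $[S^\nu:D^\lambda]$ of the Hecke algebra of type $A$ at a primitive $p$-th root of unity. Take $\nu$ to be the transpose of $(\xi,\eta^{\mathrm t})$. Then $\nu_{l+1}\le n$. The Mullineux rule \cite{Bru} and row removal \cite{Don98} give
\[
[S^\nu:D^\lambda]=[S^{(\xi,\eta^{\mathrm t})}:D^{(\xi,\sM\eta)}]=[S^{\eta^{\mathrm t}}:D^{\sM\eta}]=[S^\eta:D^\eta]=1.
\]
Thus $M_j\ne0$, and so $\ch M_j=\ch P(L)$.
\end{proof}

Theorem~\ref{thm:B} is the case in which $E$ is trivial.

\subsection{Irreducible characters}

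\begin{Cor}\label{cor:all}
For $p$ sufficiently large, the multiplicities $[Z(g):L(f)]$ and the characters of all simple modules of $G$ and $G^\circ$ are determined by ordinary affine Kazhdan--Lusztig polynomials. The same holds for the characters of the simple modules of the small quantum supergroup at $\zeta$.
\end{Cor}

\begin{proof}
Let $L(\mu)$ be restricted, and put $a=\ch Q(\mu)$. Choose $E$ of highest weight $\frac12\sum\varepsilon_i$ if $\mu$ is a spin weight, and of highest weight $\sum\varepsilon_i$ otherwise. Then $L(\mu)\otimes E^{(1)}$ is a simple $G^\circ$-module. The character $b=\ch E^{(1)}$ is given by Weyl's formula.

If $m$ is odd, Theorem~\ref{thm:formula} gives $ab$, and hence $a$. If $m$ is even, apply the theorem to $E$ and to its $\sigma$-conjugate. This gives
\[
ab+\sigma(a)\sigma(b)\qquad\text{and}\qquad a\sigma(b)+\sigma(a)b .
\]
These determine $a$, because $b^2\ne\sigma(b)^2$. By \eqref{eq:chZ} and reciprocity,
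\[
\sum_g[Z(g):L(\mu)]\,e^{g-\theta}=\frac{a}{\Pi\ch\St}.
\]

By Lemma~\ref{lem:steinberg}, every simple $G_1T$-module is obtained from a restricted module by shifting the grading. So this determines the whole decomposition matrix, and unitriangular inversion gives all $\ch L(f)$. The restricted weights needed here can be listed in advance. Among the weights congruent to a given one modulo $p$, they are those $\mu$ for which the lowest weight of $L(\mu)$ is $w_0\mu$, where $w_0$ is the longest element of the Weyl group. The lowest weight is found by successive even and odd reflections of the Borel subalgebra; compare \cite{SW}.

Lemma~\ref{lem:steinberg} and Lusztig's character formula for $\widetilde G_0$ now give the simple characters of $G^\circ$. Those of $G$ follow by Clifford theory. The quantum statement follows from Theorem~\ref{thm:A}.
\end{proof}

\end{document}
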